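\documentclass[10pt,oneside,letterpaper,final]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Pol}{\mathcal P}
\newcommand{\Ort}{\mathcal O}
\newcommand{\Av}{\mathbb E_\eta}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title[Maximal amenability of polynomials]{Maximal amenable subalgebras generated by polynomials, via derivation-comultiplications}
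\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a non-constant self-adjoint polynomial in variables of finite free Fisher information, or in free variables without atoms, lies in exactly one maximal amenable subalgebra. This subalgebra is abelian, and is generated by the centralizer of the polynomial in the free algebra. In particular, the generator subalgebra of the $q$-Gaussian factor $\Gamma_q(\R^n)$ is maximal amenable for every $-1<q<1$.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent Throughout the paper $(M,\tau)$ is a tracial W$^*$-probability space with separable predual, and subalgebras are unital. Let $M_0\subset M$ be a weakly dense $*$-subalgebra. A derivation $\Delta:M_0\to M_0\otimes M_0$ for the outer bimodule structure is called a derivation-comultiplication. We say that $\xi\in L^2(M)$ is a \textit{conjugate} for $\Delta$ if
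\begin{equation*}
\tau(\xi x)=(\tau\otimes\tau)(\Delta x),\qquad (x\in M_0).
\end{equation*}
Two examples are due to Voiculescu (\cite{fisher}, \cite{mutual}). The free difference quotient $\partial_{X:B}$ vanishes on $B$ and sends $X$ to $1\otimes1$. It has a conjugate precisely when the free Fisher information $\Phi^*(X:B)$ is finite. The derivation $\delta_{C:D}$ vanishes on $D$ and sends $c\in C$ to $c\otimes1-1\otimes c$. Its conjugate is the liberation gradient, which is zero when $C$ and $D$ are free.

Voiculescu deduced analytic subordination from the coalgebra of $\partial_{X:B}$ in \cite{coalgebra}. Curran \cite{curran} then showed that coassociativity can be dispensed with, so that the method applies to $\delta_{C:D}$ as well. What matters is that a resolvent can be recognized from its relation with the derivation, and that such a relation can be carried through a conditional expectation. Here we follow Curran in working with $\delta_{C:D}$, but turn to a problem about von Neumann algebras: given a self-adjoint element, determine the amenable subalgebras which contain it.

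The first result of this kind is due to Popa \cite{popa}. He answered a question of Kadison by proving that a generator of a free group generates a maximal amenable subalgebra of the group factor. Cameron, Fang, Ravichandran and White \cite{cfrw} proved the same for the radial element $\sum_j(u_j+u_j^*)$, and Brothier \cite{brothier} for the cup element of a planar algebra. Houdayer \cite{houdayer} and Wen \cite{wen} strengthened the first two theorems to absorption statements. Following \cite{houdayer}, we call $A\subset M$ \textit{$\Gamma$-stable} if it contains every W$^*$-subalgebra $N$ for which $N\cap A$ and $N'\cap M^\omega$ are both diffuse. Here $\omega$ is a free ultrafilter on $\mathbb N$. A diffuse abelian $\Gamma$-stable subalgebra is maximal amenable.

These proofs rest on a free product decomposition, or on an explicit basis adapted to the element. Less is known where neither is at hand. The generator subalgebra of a $q$-Gaussian factor is maximal abelian for all $-1<q<1$ by Ricard's theorem \cite{ricard}, but Parekh, Shimada and Wen \cite{psw} obtained maximal amenability only for $|q|<1/9$. In free group factors, the solution of the Peterson--Thom conjecture (\cite{hayes}, \cite{belcap}, \cite{borcol}) shows that an element without atoms has a unique maximal amenable extension, but does not identify it. To our knowledge the problem has remained open for general $q$, and for general polynomials even in free semicircular variables. We settle both cases.

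\begin{thmA}
Let $B\subset M$ be a $*$-subalgebra, let $X=X^*$ be algebraically free from $B$, and suppose that $B\langle X\rangle$ generates $M$. If $\Phi^*(X:B)<\infty$, then $W^*(X)$ is a singular maximal abelian subalgebra of $M$, and is $\Gamma$-stable.
\end{thmA}

By Bergman's theorem \cite{bergman}, the centralizer of a non-constant element $P$ of a free algebra has the form $\C[Q]$. If $P$ is self-adjoint, then $Q$ may be taken self-adjoint.

\begin{thmB}
Let $B\subset M$ be a $*$-subalgebra and let $X_1,\dotsc,X_n$ be self-adjoint elements without atoms, such that $B,\C[X_1],\dotsc,\C[X_n]$ are algebraically free and generate $M$. Suppose that each
\begin{equation*}
\delta_j=\delta_{\C[X_j]\,:\,B\langle X_l:\,l\neq j\rangle}
\end{equation*}
has a conjugate. Let $P=P^*\in\C\langle X_1,\dotsc,X_n\rangle$ involve at least two of the variables, and let $\C[Q]$ be its centralizer. Then $W^*(Q)$ is a singular maximal abelian subalgebra of $M$, and is $\Gamma$-stable.
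\end{thmB}

\begin{corC}
Let $M=W^*(X_1,\dotsc,X_n)$, where the $X_j$ are self-adjoint and either have finite free Fisher information, or are free and without atoms. Let $P$ be a non-constant self-adjoint polynomial in the $X_j$, with centralizer $\C[Q]$. Then
\begin{equation*}
\{P\}'\cap M=W^*(Q),
\end{equation*}
and this algebra contains every amenable W$^*$-subalgebra of $M$ to which $P$ belongs. This applies in particular to $q$-Gaussian variables, for every $-1<q<1$ and every finite $n$.
\end{corC}

\noindent Thus Bergman's theorem survives the passage to the weak closure. The radial subalgebra is the case $P=X_1+\dotsb+X_n$ with free arcsine variables. We do not treat arbitrary elements of the group algebra of a free group.

Let us describe the method. A derivation with a conjugate is implemented by a bilinear form $T$ on all of $M$. The relation between $T$ and $\Delta Q$, followed by the conditional expectation onto $A=W^*(Q)$ in one leg, identifies $T$ with the resolvent of $Q$ away from the diagonal of the spectrum. This determines all linear relations between polynomials with coefficients in $A$. Across the diagonal the resolvent has a jump. We show that this jump is unaffected by an element which intertwines $A$, or which commutes with a suitable central sequence, and that this forces the element into $A$.

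Several ingredients come from earlier work. The bound on $T$ for the difference quotient, and the squaring argument that proves it, are Dabrowski's \cite{dabrowski}. For $\delta$, an operator of the same kind appears as the liberation dual system of Yin \cite{yin}. The jump is a version of the difference of symbols in the theory of trace class commutators \cite{careypincus}, and such commutators were applied to non-commutative polynomials in \cite{cs}. Our use of compactness is modelled on \cite{peterson} and \cite{ozawa}. Lemma \ref{orth} takes the place of Popa's asymptotic orthogonality property, and the central form in Section 5 is analogous to the central states of \cite{boucar}.

The argument occupies five sections.

Section 1 collects what we need about the free algebra, and chooses a derivation adapted to $Q$.

In Section 2 we construct $T$, allowing for the failure of coassociativity.

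In Section 3 we identify $T$ with a resolvent and find the linear relations over $A$.

Section 4 computes the jump and shows that $A$ is maximal abelian and singular.

Section 5 proves $\Gamma$-stability and derives Corollary C.

\section{Polynomials and their derivatives}

\noindent No trace is involved in this section. We write $\Pol=\C\langle X_1,\dotsc,X_n\rangle$ for the free algebra, with the involution that fixes each $X_j$.

\begin{rmk}\label{facts}
Let $P=P^*$ be non-constant, with centralizer $\C[Q]$. The centralizer is $*$-closed. Whichever of $Q+Q^*$ and $i(Q-Q^*)$ is non-constant generates it, by comparison of degrees, so we take $Q=Q^*$. Moreover $Q$ is not a polynomial of degree at least two in another element of $\Pol$, since that element would commute with $P$. We will use the following results.
\begin{enumerate}
\item For such a $Q$, the polynomial $Q-\lambda$ is irreducible in $\Pol$ for all but finitely many $\lambda\in\C$ (Vol\v{c}i\v{c} \cite{volcic}).
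\item If two principal left ideals of $\Pol$ have non-zero intersection, then their sum is principal (Cohn \cite{cohn}).
\item If $F\in\Pol$ is irreducible and $F(0)\neq0$, then for all large $m$, $\det F(Z)$ is an irreducible polynomial in the entries of $Z\in M_m(\C)^n$ (Helton, Klep and Vol\v{c}i\v{c} \cite{hkv}).
\item If $F\neq0$, then $\det F(Z)$ is not identically zero on $M_m(\C)^n$ for all large $m$ (Amitsur, see \cite[Theorem 3.2.6]{rowen}).
\end{enumerate}
\end{rmk}

\begin{lem}\label{eigenring}
Suppose that $Q-\lambda$ is irreducible and $Q(0)\neq\lambda$. If $F\in\Pol$ and $\lambda'\in\C$ satisfy $(Q-\lambda')F\in\Pol(Q-\lambda)$, then $F\in\C+\Pol(Q-\lambda)$.
\end{lem}

\begin{proof}
We may assume $F\notin\Pol(Q-\lambda)$. The ideal $\Pol F+\Pol(Q-\lambda)$ is principal by (ii), so it equals $\Pol$ by irreducibility. Hence, for any tuple of matrices $Z$, the matrix $F(Z)$ maps $\Ker(Q(Z)-\lambda)$ injectively into $\Ker(Q(Z)-\lambda')$.

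By (iii), $\det(Q(Z)-\lambda)$ therefore divides $\det(Q(Z)-\lambda')$ for all large $m$. These polynomials have the same leading form, by (iv) applied to the leading form of $Q$, so they are equal. Taking $Z=0$ for two consecutive values of $m$ gives $\lambda'=\lambda$.

Now choose $Z$ with $\Ker(Q(Z)-\lambda)\neq0$, and let $t$ be an eigenvalue of $F(Z)$ on this space. The polynomial $F-t$ satisfies the hypothesis of the lemma and is not injective there. By the first paragraph, $F-t\in\Pol(Q-\lambda)$.
\end{proof}

\begin{rmk}\label{cases}
Theorems A and B will be proved together. Let $d=\deg Q$, and fix a monomial $w_0$ of degree $d$ which occurs in $Q$. After renumbering the variables, $w_0$ ends in $X_1$. We consider two cases.
\begin{itemize}
\item[(A)] $n=1$, $Q=X_1$ and $\Delta=\partial_{X_1:B}$.
\item[(B)] $Q$ involves at least two variables, and $\Delta=i(\delta_2+\dotsb+\delta_n)=i\,\delta_{\C\langle X_2,\dotsc,X_n\rangle:B\langle X_1\rangle}$.
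\end{itemize}
In both cases $\Delta(x^*)=(\Delta x)^\dagger$, where $\dagger$ is the conjugate-linear map with $(a\otimes b)^\dagger=b^*\otimes a^*$. We fix an expression
\begin{equation*}
\Delta Q=\sum_k a_k\otimes b_k
\end{equation*}
in which the $a_k$ are linearly independent, and so are the $b_k$. Since $Q=Q^*$, the $a_k^*$ and the $b_k$ have the same linear span.
\end{rmk}

\begin{lem}\label{legs}\hfill
\begin{enumerate}
\item For $\lambda\in\R$, no non-zero linear combination of the $a_k$ lies in $(Q-\lambda)\Pol$, and no non-zero linear combination of the $b_k$ lies in $\Pol(Q-\lambda)$.
\item The space $\mathcal I=\sum_k\Pol\, b_k\,\C[Q]$ contains $\rho(Q)$ for some non-zero $\rho\in\C[t]$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (A) we have $\Delta Q=1\otimes1$, and both claims are clear. In case (B), let $e(u)=1$ if the monomial $u$ ends in a variable other than $X_1$, and $e(u)=0$ otherwise. For a monomial $w$,
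\begin{equation*}
\Delta w=i\sum_{w=uv}\bigl(e(u)-e(v^*)\bigr)\,u\otimes v.
\end{equation*}
So the $a_k$ are combinations of monomials of degree at most $d$ other than $w_0$. A non-zero element of $(Q-\lambda)\Pol$ of degree at most $d$ is a multiple of $Q-\lambda$, and so involves $w_0$. This proves the first half of (i), and the second follows by taking adjoints.

For (ii), write $\Delta Q=i\sum_u u\otimes H_u$, where $u$ runs over the monomials. Each $H_u$ is a combination of the $b_k$. Put $Q_1=Q(X_1,0,\dotsc,0)$. Then $Q-Q_1=-\sum_{l\geq0}X_1^lH_{X_1^l}\in\mathcal I$, and hence
\begin{equation*}
Q^m-Q_1^m=\sum_{l=0}^{m-1}Q_1^l(Q-Q_1)Q^{m-1-l}\in\mathcal I.
\end{equation*}
Among the initial segments $u$ of monomials of $Q$ with $e(u)=1$, choose a longest one. Then $H_u$ is a non-zero polynomial in $X_1$ alone. As $\C[X_1]/(H_u)$ is finite dimensional, $H_u$ divides $\rho(Q_1)$ for some $\rho\neq0$. Thus $\rho(Q_1)\in\mathcal I$, and so $\rho(Q)\in\mathcal I$.
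\end{proof}

\section{The bilinear form of a derivation-comultiplication}

\noindent We now show that a derivation with a conjugate has a weak extension to all of $M$. Coassociativity is replaced by an explicit formula for its defect.

\begin{rmk}\label{axioms}
In this section $\Delta$ is either $\partial_{X:B}$ or $i\delta_{C:D}$, defined on a weakly dense $*$-subalgebra $M_0$, and has a conjugate $\xi$. We write $\Delta y=\sum y'\otimes y''$. As before $\Delta(y^*)=(\Delta y)^\dagger$, so that $\xi=\xi^*$. We also have
\begin{equation}\label{defect}
(\Delta\otimes\id)\Delta y-(\id\otimes\Delta)\Delta y=\kappa\sum y'\otimes1\otimes y'',
\end{equation}
with $\kappa=0$ for $\partial$ and $\kappa=i$ for $i\delta$. Indeed, both sides are derivations into $M_0^{\otimes3}$, and they agree on generators.
\end{rmk}

\begin{rmk}
Put $L=(\tau\otimes\id)\Delta$ and $R=(\id\otimes\tau)\Delta$, so that $R(y^*)=L(y)^*$. For $z,y,c\in M_0$ define
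\begin{align*}
L_z(y)&=L(zy)-L(z)y, & c\star z&=c\xi z-cL(z)-R(c)z,\\
R_c(y)&=R(yc)-yR(c), & T(z,c)&=\tau(L(z)c),
\end{align*}
and set $[z,y,c]=T(zy,c)-T(z,yc)$. The product rule gives
\begin{equation}\label{slices}
L_z(y)=\sum\tau(zy')y'',\qquad R_c(y)=\sum y'\tau(y''c),\qquad [z,y,c]=\sum\tau(zy')\tau(y''c).
\end{equation}
Expanding $\tau(\xi zyc)$ and $\tau(\xi zc)$, we find
\begin{equation}\label{bracket}
[z,y,c]=\tau(L_z(y)c)=\tau(zR_c(y))=\tau\bigl(y(c\star z)\bigr),\qquad T(z,c)=\tau(\xi zc)-\tau(zR(c)).
\end{equation}
Note also that $(c\star z)^*=z^*\star c^*$ and $R_c(y)^*=L_{c^*}(y^*)$.
\end{rmk}

\begin{lem}\label{product}
For $x_1,\dotsc,x_4\in M_0$,
\begin{align*}
\tau\bigl((x_1\star x_2)(x_3\star x_4)\bigr)&=\tau\bigl(\xi(x_2x_3\star x_4x_1)\bigr)+\tau\bigl(L_{x_2}(x_3)L_{x_4}(x_1)\bigr)+\tau\bigl(R_{x_3}(x_2)R_{x_1}(x_4)\bigr)\\
&\quad+\kappa\,\tau(x_4x_1)\tau(L(x_2)x_3)-\kappa\,\tau(x_2x_3)\tau(x_4R(x_1)).
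\end{align*}
\end{lem}

\begin{proof}
Applying $\tau$ to the first or the last leg of \eqref{defect} gives
\begin{equation*}
\Delta L(y)=(L\otimes\id)\Delta y-\kappa\,1\otimes L(y),\qquad \Delta R(y)=(\id\otimes R)\Delta y+\kappa\,R(y)\otimes1.
\end{equation*}
Take $\xi_0\in M_0$, and define $\star_0$ in the same way as $\star$ with $\xi_0$ in place of $\xi$. By the product rule,
\begin{align*}
\Delta(x_1\star_0x_2)&=x_1(\Delta\xi_0)x_2+\sum x_1'\otimes(x_1''\star_0x_2)+\sum(x_1\star_0x_2')\otimes x_2''\\
&\quad+\kappa\,x_1\otimes L(x_2)-\kappa\,R(x_1)\otimes x_2.
\end{align*}
Apply the functional $a\otimes b\mapsto\tau(x_4a)\tau(bx_3)$. By \eqref{slices} and \eqref{bracket}, the left side becomes $\tau((x_1\star_0x_2)(x_3\star x_4))$, and the first three terms on the right become
\begin{equation*}
\tau\bigl(\xi_0(x_2x_3\star x_4x_1)\bigr)+\tau\bigl(x_3(L_{x_4}(x_1)\star_0x_2)\bigr)+\tau\bigl(x_4(x_1\star_0R_{x_3}(x_2))\bigr).
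\end{equation*}
Let $\xi_0\to\xi$ in $L^2(M)$, and apply \eqref{bracket} to the last two of these.
\end{proof}

\begin{prop}\label{bound}
The map $L$ extends to a linear map $M\to L^2(M)$ such that $|L(z)|_2\leq K_0\norm z$ for some constant $K_0$, and
\begin{equation*}
\lim_{\epsilon\to0}\ \sup\{|L(z)|_2:\norm z\leq1,\ |z|_2\leq\epsilon\}=0.
\end{equation*}
\end{prop}

\begin{proof}
Let $z\in M_0$ be a contraction, and put $\nu(z)=|1\star z|_2=|\xi z-L(z)|_2$. Lemma \ref{product} with $(x_1,x_2,x_3,x_4)=(z^*,1,1,z)$ reads
\begin{equation}\label{square}
\nu(z)^2=\tau\bigl(\xi(1\star zz^*)\bigr)-\kappa\,\tau(zL(z)^*).
\end{equation}
So $\nu(z)^2\leq|\xi|_2\,\nu(zz^*)+\nu(z)+|\xi|_2$. With $C=4|\xi|_2+4$, it follows that $(1+\nu(z))^2\leq C(1+\nu(zz^*))$. By iteration,
\begin{equation*}
\left(\frac{1+\nu(z)}{C}\right)^{2^{l+1}}\leq\frac{1+\nu\bigl((zz^*)^{2^l}\bigr)}{C}.
\end{equation*}
The right side is $O(2^l)$ by the product rule. Hence $1+\nu(z)\leq C$, which gives the bound on $M_0$.

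For $\xi_0\in M_0$ we have $\tau(\xi_0(1\star zz^*))=\tau(zz^*R(\xi_0))$ by \eqref{bracket}. Thus \eqref{square} yields
\begin{equation*}
\nu(z)^2\leq C|\xi-\xi_0|_2+\norm{R(\xi_0)}\,|z|_2^2+K_0|z|_2.
\end{equation*}
So $\nu(z)\to0$ as $|z|_2\to0$, uniformly over contractions. The same holds for $|\xi z|_2$, and hence for $|L(z)|_2$. The extension now exists by Kaplansky's density theorem.
\end{proof}

\begin{rmk}\label{extension}
We extend $R$, $L_z$, $R_c$, $\star$, $T$ and the bracket to $M$ by their defining formulas. They are $|\cdot|_2$-continuous on bounded sets, in each variable separately. So \eqref{bracket} and Lemma \ref{product} hold on $M$, while \eqref{slices} holds for $y\in M_0$ and $z,c\in M$. By Proposition \ref{bound} and \eqref{bracket}, there is a constant $K$ such that
\begin{equation}\label{Tbound}
|T(z,c)|\leq K\norm z|c|_2,\qquad |T(z,c)|\leq K|z|_2\norm c,\qquad |[z,y,c]|\leq2K\norm z|y|_2\norm c.
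\end{equation}
\end{rmk}

\begin{lem}\label{compact}
Given $y\in M$ and $\epsilon>0$, there are $y_1,\dotsc,y_r\in M$ such that
\begin{equation*}
|[z,y,c]|\leq\epsilon+\sum_l|\tau(zy_l)|
\end{equation*}
for all contractions $z,c\in M$. In particular $[z_m,y,c_m]\to0$ for bounded sequences with $z_m\to0$ weakly.
\end{lem}

\begin{proof}
By \eqref{Tbound} we may replace $y$ by an element of $M_0$ at the cost of $\epsilon$. Now use \eqref{slices}.
\end{proof}

\begin{rmk}
Let $\widetilde M$ be the algebra of operators affiliated with $M$. An $m\times m$ matrix over $\Pol$ is \textit{full} if it is not the product of an $m\times(m-1)$ matrix and an $(m-1)\times m$ matrix over $\Pol$. We need the following theorem of Mai, Speicher and Yin \cite{msy}. Suppose that the only finite rank operators $K_j$ on $L^2(M)$ with $\sum_j[K_j,X_j]=0$ are $K_1=\dotsb=K_n=0$. Then every full matrix over $\Pol$ is invertible over $\widetilde M$.
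\end{rmk}

\begin{prop}\label{full}
Under the hypotheses of Theorem A or B, every full matrix over $\Pol$ is invertible over $\widetilde M$. In particular, non-constant self-adjoint elements of $\Pol$ have no atoms.
\end{prop}

\begin{proof}
In Theorem A the variable $X$ has no atoms, since an eigenprojection $p$ satisfies $0=[p,X,p]=\tau(p)^2$. So in either case no non-zero finite rank operator commutes with an $X_j$. It remains to show, in the setting of Theorem B, that $\sum_j[K_j,X_j]=0$ forces each summand to vanish.

Identify $z\otimes c\in L^2(M)\otimes L^2(M)$ with the operator $\zeta\mapsto\tau(z\zeta)c$. If $K_j=\sum_lz_{jl}\otimes c_{jl}$, then
\begin{equation*}
[K_j,X_j]=\sum_l(z_{jl}X_j\otimes c_{jl}-z_{jl}\otimes X_jc_{jl}).
\end{equation*}
There are projections $p\in M$, of trace arbitrarily close to $1$, such that all $pz_{jl}$ and $c_{jl}p$ are bounded. Fix $j$, let $T_j$ be the form associated with $i\delta_j$, and let $x,x'\in M$. Apply the functional $z\otimes c\mapsto T_j(xpz,cpx')$ to the given relation. By \eqref{slices}, the result is
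\begin{equation*}
\bigl(\tau(xp\,\cdot\,)\otimes\tau(\,\cdot\,px')\bigr)\bigl([K_j,X_j]\bigr)=0.
\end{equation*}
Letting $\tau(p)\to1$ gives $[K_j,X_j]=0$.
\end{proof}

\section{Resolvents and linear relations}

\noindent For the rest of the paper we assume the hypotheses of Theorem A or B, with $Q$ and $\Delta$ as in \ref{cases}. The purpose of this section is to show that the linear relations between polynomials, with coefficients in $W^*(Q)$, are only the obvious ones.

\begin{rmk}
Let $A=W^*(Q)$, and let $E$ be the trace preserving conditional expectation onto $A$. We identify $A$ with $L^\infty(\R,\mu)$, where the distribution $\mu$ of $Q$ has no atoms by Proposition \ref{full}. Almost everywhere will always refer to $\mu$. Choosing a version of $E(w)$ for each monomial $w$, we obtain linear functionals $\varphi_\lambda(F)=E(F)(\lambda)$ on $\Pol$. For almost every $\lambda$, $\varphi_\lambda(1)=1$ and $\varphi_\lambda$ vanishes on $\Pol(Q-\lambda)+(Q-\lambda)\Pol$. For a monomial $c$, define
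\begin{equation*}
D_{\lambda,c}:\Pol\to\Pol,\qquad D_{\lambda,c}F=\sum F'\,\varphi_\lambda(cF'').
\end{equation*}
Thus $D_{\lambda,c}$ comes from $\Delta$ by taking a conditional expectation in the second leg.
\end{rmk}

\begin{prop}\label{resolvent}
Let $I$ be a compact interval contained in an open interval $I'$, and let $p=1_{I'}(Q)$. If $z\in M$ satisfies $zp=0$, and $g\in A$ is supported in $I$, then for every monomial $c$,
\begin{equation*}
T(z,gc)=\int g(\lambda)\,\tau\bigl(z(Q-\lambda)^{-1}D_{\lambda,c}Q\bigr)\,d\mu(\lambda).
\end{equation*}
\end{prop}

\begin{proof}
Take a circle around $I$ which meets $\R$ in $I'\setminus I$. For $\zeta$ on this circle put
\begin{equation*}
r_1(\zeta)=(1-p)(Q-\zeta)^{-1},\qquad r_2(\zeta)=1_I(Q)(Q-\zeta)^{-1}.
\end{equation*}
Computing $[zr_1(\zeta),Q-\zeta,r_2(\zeta)gc]$ from its definition and from \eqref{slices}, we get
\begin{equation*}
T(z,r_2(\zeta)gc)-T(zr_1(\zeta),gc)=\sum_k\tau(zr_1(\zeta)a_k)\int\frac{g(\lambda)\varphi_\lambda(cb_k)}{\lambda-\zeta}\,d\mu(\lambda).
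\end{equation*}
Integrate against $-d\zeta/2\pi i$. Since $r_1$ is holomorphic near the closed disk, Cauchy's formula gives the result.
\end{proof}

\begin{prop}\label{relations}
Suppose that $F_1,\dotsc,F_r\in\Pol$ and $f_1,\dotsc,f_r\in A$ satisfy $\sum_lF_lf_l=0$. Then
\begin{equation*}
F^\lambda:=\sum_lf_l(\lambda)F_l\in\Pol(Q-\lambda)
\end{equation*}
for almost every $\lambda$.
\end{prop}

\begin{proof}
We first show that for almost every $\lambda$, and every monomial $c$,
\begin{equation}\label{schur}
D_{\lambda,c}F^\lambda=F^\lambda(Q-\lambda)^{-1}D_{\lambda,c}Q\qquad\text{in }\widetilde M.
\end{equation}
Let $I,I',p,g$ be as in Proposition \ref{resolvent}, where the intervals have rational endpoints. Let $p'$ be the largest projection with $p'F_lp=0$ for all $l$, so that $\tau(1-p')\leq r\mu(I')$. Since $\sum F_lf_l=0$, for $z\in Mp'$ we have
\begin{equation*}
\sum_l[z,F_l,f_lgc]=\sum_lT(zF_l,f_lgc).
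\end{equation*}
Evaluating the left side by \eqref{slices} and the right side by Proposition \ref{resolvent},
\begin{equation*}
\int g(\lambda)\,\tau\bigl(zD_{\lambda,c}F^\lambda\bigr)\,d\mu(\lambda)=\int g(\lambda)\,\tau\bigl(zF^\lambda(Q-\lambda)^{-1}D_{\lambda,c}Q\bigr)\,d\mu(\lambda).
\end{equation*}
Let $g$ vary, and let $z$ run through a countable $|\cdot|_2$-dense subset of $Mp'$. We find that for almost every $\lambda\in I$, equation \eqref{schur} holds after multiplication on the left by $p'$. There are countably many pairs $(I,I')$, and $\tau(p')\to1$ as $I'$ shrinks to $\lambda$. This proves \eqref{schur}.

After discarding a further null set, $Q-\lambda$ is irreducible and $\rho(\lambda)\neq0$, with $\rho$ as in Lemma \ref{legs}. Then $\varphi_\lambda$ does not vanish on $\mathcal I$, so $\varphi_\lambda(cb_k)\neq0$ for some monomial $c$ and some $k$. By Lemma \ref{legs}(i), $D_{\lambda,c}Q=\sum_k\varphi_\lambda(cb_k)a_k$ is not in $(Q-\lambda)\Pol$.

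By \eqref{schur}, the matrix on the left below is not invertible over $\widetilde M$. Proposition \ref{full} therefore gives a factorization over $\Pol$,
\begin{equation*}
\begin{pmatrix}Q-\lambda&D_{\lambda,c}Q\\F^\lambda&D_{\lambda,c}F^\lambda\end{pmatrix}=\begin{pmatrix}G_1\\G_2\end{pmatrix}\begin{pmatrix}H_1&H_2\end{pmatrix}.
\end{equation*}
If $H_1$ were constant, then $D_{\lambda,c}Q=G_1H_2$ would lie in $(Q-\lambda)\Pol$. So $G_1$ is constant by irreducibility, and $F^\lambda=G_2H_1\in\Pol(Q-\lambda)$.
\end{proof}

\begin{rmk}\label{Odef}
Consider the left $A$-module
\begin{equation*}
\Ort=\{c\in M:E(cb_k)=0\text{ for all }k\}.
\end{equation*}
For $c\in\Ort$ we have $T(zQ,c)=T(z,Qc)$ by \eqref{slices}. Iterating, and then using \eqref{Tbound}, we obtain
\begin{equation}\label{balanced}
T(za,c)=T(z,ac),\qquad(z\in M,\ a\in A,\ c\in\Ort).
\end{equation}
By \eqref{bracket} this says that $R(ac)=aR(c)$. Taking adjoints,
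\begin{equation}\label{modular}
L(c^*a)=L(c^*)a,\qquad(a\in A,\ c\in\Ort).
\end{equation}
\end{rmk}

\begin{cor}\label{gram}
If $f_k\in A$ and $\sum b_kf_k=0$, or $\sum f_ka_k=0$, then all $f_k$ vanish. Moreover, there are projections $p_m\in A$ increasing to $1$, and constants $C_m$, with the following properties.
\begin{enumerate}
\item If $x\in M$ and $\tau(cx)=0$ for all $c\in\Ort$, then $xp_m\in\sum_kb_kA$.
\item For $c\in M$, the $|\cdot|_2$-distance to $\Ort$ satisfies
\begin{equation*}
\dist(c,\Ort)\leq\norm c|1-p_m|_2+C_m\sum_k|E(cb_k)|_2.
\end{equation*}
\end{enumerate}
\end{cor}

\begin{proof}
The first statement follows from Proposition \ref{relations} and Lemma \ref{legs}(i). It implies that the positive matrix $G=(E(b_k^*b_l))_{k,l}$ is invertible almost everywhere, since a measurable choice of vectors in its kernel would give a relation. Let $p_m$ be the indicator of $\{\lambda:G(\lambda)\geq1/m\}$, and put
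\begin{equation*}
\pi_m(x)=\sum_{k,l}b_k\,(G^{-1})_{kl}\,E(b_l^*x)\,p_m\in\sum_kb_kA.
\end{equation*}
Then $c_0=(xp_m-\pi_m(x))^*$ belongs to $\Ort$. Taking $x=c^*$ gives (ii). In the situation of (i) we have $\tau(c_0xp_m)=\tau(c_0x)=0$ and $\tau(c_0\pi_m(x))=0$. Thus $\tau(c_0c_0^*)=0$, and $xp_m=\pi_m(x)$.
\end{proof}

\section{Maximal commutativity and singularity}

\noindent We next compare the two boundary values of the resolvent of $Q\otimes1-1\otimes Q$ at zero. Their difference gives a test for membership in $\Ort$, which we apply to the intertwiners of $A$.

\begin{rmk}
Put $U_s=e^{isQ}$. For a bounded continuous function $\psi$ on $\R$, and $\eta>0$, define
\begin{equation*}
\Av\psi=\frac\eta2\int_\R e^{-\eta|s|}\psi(s)\,ds,\qquad J_\eta\psi=\eta\int_\R\sgn(s)\,e^{-\eta|s|}\psi(s)\,ds.
\end{equation*}
These operations will always act in the variable $s$. The functional $J_\eta$ annihilates constants, and $|J_\eta\psi|\leq2\,\Av|\psi|$. If $\psi$ has a bounded continuous derivative, then $J_\eta\psi=\int e^{-\eta|s|}\psi'(s)\,ds$.
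\end{rmk}

\begin{lem}\label{wiener}
For every $y\in M$,
\begin{equation*}
\lim_{\eta\to0}\ \sup_{\norm z\leq1}\ \Av\sup_{\norm c\leq1}\bigl|[zU_s,y,c]\bigr|=0.
\end{equation*}
\end{lem}

\begin{proof}
If $\norm x\leq1$, then $\tau(xU_s)=\int e^{is\lambda}E(x)(\lambda)\,d\mu(\lambda)$, and so
\begin{equation*}
\Av|\tau(xU_s)|^2\leq\iint\frac{\eta^2}{\eta^2+(\lambda-t)^2}\,d\mu(\lambda)\,d\mu(t).
\end{equation*}
This tends to zero because $\mu$ has no atoms. Now apply Lemma \ref{compact}.
\end{proof}

\begin{prop}\label{jump}
Let $c\in M$. Suppose that for every $z\in M$,
\begin{equation*}
\lim_{\eta\to0}\ \sup_g\ \bigl|J_\eta T\bigl(zU_s,U_s^*g(Q)c\bigr)\bigr|=0,
\end{equation*}
where $g$ runs over the Borel functions on $\R$ bounded by $1$. Then $c\in\Ort$.
\end{prop}

\begin{proof}
Put $\alpha_k=E(a_kz)$ and $f_k=E(cb_k)$. By \eqref{slices},
\begin{equation*}
\frac d{ds}T\bigl(zU_s,U_s^*g(Q)c\bigr)=i\,[zU_s,Q,U_s^*g(Q)c]=i\sum_k\iint e^{is(t-\lambda)}\alpha_k(t)g(\lambda)f_k(\lambda)\,d\mu(t)\,d\mu(\lambda).
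\end{equation*}
Therefore
\begin{equation*}
J_\eta T\bigl(zU_s,U_s^*g(Q)c\bigr)=i\sum_k\int \Pi_\eta[\alpha_k]\,gf_k\,d\mu,\qquad\text{where }\ \Pi_\eta[\alpha](\lambda)=\int\frac{2\eta\,\alpha(t)\,d\mu(t)}{\eta^2+(\lambda-t)^2}.
\end{equation*}
Two classical facts about Poisson integrals hold for every finite positive measure $\mu$. First, $\Pi_\eta[1]$ converges $\mu$-almost everywhere to a limit in $(0,\infty]$. Second, $\Pi_\eta[\alpha]/\Pi_\eta[1]\to\alpha$ $\mu$-almost everywhere, by the relative Fatou theorem \cite{doob}. It follows that
\begin{equation*}
\frac{\Pi_\eta[\alpha_k]}{1+\Pi_\eta[1]}\longrightarrow\theta\alpha_k
\end{equation*}
boundedly and almost everywhere, for a function $\theta$ with $0<\theta\leq1$.

Take $g=g_0/(1+\Pi_\eta[1])$, where $g_0$ is any Borel function bounded by $1$. The hypothesis gives $\int g_0\theta\sum\alpha_kf_k\,d\mu=0$, so $\sum\alpha_kf_k=0$. Thus $\tau(\sum f_ka_kz)=0$ for all $z$, that is, $\sum f_ka_k=0$. By Corollary \ref{gram}, every $f_k$ is zero.
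\end{proof}

\begin{prop}\label{intertwiner}
Suppose that $y\in M$ and $Qy=y\phi$ for some self-adjoint $\phi\in A$. Then $y\in A$. In particular, $A$ is maximal abelian and singular.
\end{prop}

\begin{proof}
We first show that $y\Ort\subset\Ort$. For bounded Borel $g$ we have $g(Q)y=yg(\phi)$. Let $c\in\Ort$, and put $c_s=e^{-is\phi}g(\phi)c\in\Ort$. Using \eqref{balanced},
\begin{align*}
T\bigl(zU_s,U_s^*g(Q)yc\bigr)&=T(zU_s,yc_s)\\
&=T(zye^{is\phi},c_s)-[zU_s,y,c_s]\\
&=T(zy,g(\phi)c)-[zU_s,y,c_s].
\end{align*}
The first term does not depend on $s$. So $yc\in\Ort$ by Lemma \ref{wiener} and Proposition \ref{jump}.

It follows that $\tau(c\,b_kQ^ly)=\tau(E(ycb_k)Q^l)=0$ for all $c\in\Ort$ and $l\geq0$. By Corollary \ref{gram}(i), $b_kQ^lyp_m$ lies in the linear span of $\Pol A$. By Lemma \ref{legs}(ii), so does
\begin{equation*}
x=\rho(Q)yp_m.
\end{equation*}
Write $x=\sum F_lf_l$, and let $F^\lambda=\sum f_l(\lambda)F_l$. Proposition \ref{relations}, applied to the relation $Qx-x\phi=0$, shows that
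\begin{equation*}
(Q-\phi(\lambda))F^\lambda\in\Pol(Q-\lambda)
\end{equation*}
almost everywhere. So $F^\lambda\in\C+\Pol(Q-\lambda)$ almost everywhere, by Lemma \ref{eigenring}. Consequently
\begin{equation*}
E(x^*x)(\lambda)=\varphi_\lambda\bigl((F^\lambda)^*F^\lambda\bigr)=|\varphi_\lambda(F^\lambda)|^2=|E(x)(\lambda)|^2,
\end{equation*}
which forces $x\in A$. Letting $m\to\infty$, we get $\rho(Q)(y-E(y))=0$. Since $\rho(Q)$ has no kernel, $y\in A$.

For the last statement, take $\phi=Q$ if $y$ commutes with $A$, and $\phi=y^*Qy$ if $y$ is a unitary normalizing $A$.
\end{proof}

\begin{rmk}
Singularity is well known to imply weak mixing. We will need a uniform version of this fact, so we give the argument.
\end{rmk}

\begin{cor}\label{mixing}
If $y\in M$ and $E(y)=0$, then
\begin{equation*}
\lim_{\eta\to0}\ \sup_{\norm c\leq1}\ \Av\dist(yU_s^*c,\Ort)=0.
\end{equation*}
\end{cor}

\begin{proof}
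By Corollary \ref{gram}(ii), it is enough to show that $\Av|E(yU_s^*x)|_2^2\to0$ uniformly over contractions $x$. In the basic construction $\langle M,e_A\rangle$, with its canonical trace, we have
\begin{equation*}
\Av|E(yU_s^*x)|_2^2=\Tr(Y_\eta\,xe_Ax^*)\leq\Tr(Y_\eta^2)^{1/2},\qquad\text{where }\ Y_\eta=\Av(U_sy^*e_AyU_s^*).
\end{equation*}
By the mean ergodic theorem, $Y_\eta$ converges in $L^2(\Tr)$ to a positive operator $Y$ which commutes with $Q$. Also $Ye_A=0$, because $E(y)=0$.

Suppose that $Y\neq0$. Then $Y$ has a non-zero spectral projection $f\leq1-e_A$ of finite trace, and $f$ commutes with $Q$. The algebra $\langle M,e_A\rangle$ is of type I, and its center is the right action of $A$. So $f\langle M,e_A\rangle f$ is finite of type I, and $Qf$ can be diagonalized in it \cite{kadison}. This gives a non-zero vector $\zeta\in L^2(M)\ominus L^2(A)$ and a self-adjoint $\phi\in A$ with $Q\zeta=\zeta\phi$.

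Now $\zeta^*\zeta$ commutes with $\phi$, so the bounded operators $\zeta1_{[0,m]}(|\zeta|)$ satisfy the same equation as $\zeta$. They lie in $A$ by Proposition \ref{intertwiner}. Hence $\zeta\in L^2(A)$, a contradiction.
\end{proof}

\section{Maximal amenability}

\noindent A central sequence for a subalgebra $N$ turns $T$ into a form which commutes with $N$. The main point of this section is that, when $N\cap A$ is diffuse, the two forms agree on $M\times\Ort$. Proposition \ref{jump} then places $N$ inside $A$.

\begin{lem}\label{orth}
Let $u\in A$ be a Haar unitary, and let $c\in\Ort$. Then
\begin{equation*}
\lim_{m\to\infty}\ \sup\ \Bigl|\frac1m\sum_{l=1}^m(u^{-l}c)\star z_l\Bigr|_2=0,
\end{equation*}
where the supremum is over all contractions $z_1,\dotsc,z_m\in M$.
\end{lem}

\begin{proof}
The summands are bounded in $L^2(M)$. So it suffices to show that the inner product of the $l$-th and the $l'$-th tends to zero as $|l-l'|\to\infty$, uniformly in the contractions. This inner product is given by Lemma \ref{product}, with
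\begin{equation*}
x_1=z_{l'}^*,\qquad x_2=c^*u^{l'},\qquad x_3=u^{-l}c,\qquad x_4=z_l.
\end{equation*}
Put $v=u^{l'-l}$. Both $v$ and $x_2x_3=c^*vc$ tend weakly to zero. We consider the five terms in turn.

In the first term, $x_2x_3\star x_4x_1$ is bounded in $L^2(M)$, so we may replace $\xi$ by an element $\xi_0\in M_0$ with a uniformly small error. The term then becomes $\sum\tau(x_4x_1\xi_0')\tau(\xi_0''c^*vc)$, which tends to zero.

In the second term, $L_{x_4}(x_1)$ is bounded in $L^2(M)$. By \eqref{modular},
\begin{equation*}
L_{x_2}(x_3)=L_{c^*v}(c),\qquad\text{and}\qquad L_{c^*v}(x)=L(c^*vx)-L(c^*)vx\quad(x\in M).
\end{equation*}
By Proposition \ref{bound}, $|L_{c^*v}(x)|_2$ is small, uniformly in $v$, when $x$ is bounded and $|x|_2$ is small. So we may replace $L_{c^*v}(c)$ by $L_{c^*v}(c_0)$, where $c_0\in M_0$ and $\norm{c_0}\leq\norm c$. But $L_{c^*v}(c_0)=\sum\tau(c^*vc_0')c_0''\to0$. Hence $|L_{x_2}(x_3)|_2\to0$.

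The third term is treated in the same way, because $R_{x_3}(x_2)^*=L_{c^*v^*}(c)$.

The last two terms are bounded multiples of $\tau(L(x_2)x_3)=\tau(L(c^*)vc)$ and of $\tau(c^*vc)$. Both tend to zero.
\end{proof}

\begin{rmk}\label{central}
Let $N\subset M$ be a W$^*$-subalgebra such that $N\cap A$ and $N'\cap M^\omega$ are diffuse. Fix a Haar unitary $u\in N\cap A$. A diagonal argument, applied to the powers of a Haar unitary in $N'\cap M^\omega$, gives unitaries $v_m\in M$ such that $v_m\to0$ weakly and $|v_my-yv_m|_2\to0$ for all $y\in N$. Define
\begin{equation*}
S(z,c)=\lim_{m\to\omega}T(zv_m,v_m^*c),\qquad\beta=S-T.
\end{equation*}
The form $S$ satisfies the first two bounds in \eqref{Tbound}. Moreover,
\begin{equation}\label{Scentral}
S(zy,c)=S(z,yc),\qquad(y\in N).
\end{equation}
Indeed, by \eqref{Tbound} the difference of the two sides is $\lim_\omega[zv_m,y,v_m^*c]$, which is zero by Lemma \ref{compact}.
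\end{rmk}

\begin{prop}\label{support}
For $z,c\in M$ we have $|\beta(z,c)|\leq2K\norm z\dist(c,\Ort)$.
\end{prop}

\begin{proof}
It is enough to show that $\beta(z,c)=0$ when $c\in\Ort$ and $\norm z\leq1$. By \eqref{balanced} and \eqref{Scentral}, $\beta(z,c)=\beta(zu^l,u^{-l}c)$ for every $l$. By \eqref{bracket},
\begin{equation*}
\beta(zu^l,u^{-l}c)=-\lim_{m\to\omega}[zu^lv_m,v_m^*,u^{-l}c]=-\lim_{m\to\omega}\tau\Bigl(v_m^*\bigl((u^{-l}c)\star(zu^lv_m)\bigr)\Bigr).
\end{equation*}
Average over $1\leq l\leq r$, let $r\to\infty$, and apply Lemma \ref{orth}.
\end{proof}

\begin{rmk}
Together with Proposition \ref{intertwiner}, the next result completes the proofs of Theorems A and B.
\end{rmk}

\begin{thm}
The subalgebra $A=W^*(Q)$ is $\Gamma$-stable in $M$.
\end{thm}

\begin{proof}
Let $N$ be as in \ref{central}, and let $y\in N$ be a unitary. Put $h=E(y)$ and $f=1-hh^*$. We will show that $f=0$, which implies $y\in A$.

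For contractions $z,c\in M$, write $z_s=zU_s$ and $c_s=U_s^*c$. Write $\psi_1\sim\psi_2$ if $\Av|\psi_1-\psi_2|\to0$ as $\eta\to0$, uniformly in $z$ and $c$. We have two rules.
\begin{enumerate}
\item By \eqref{Scentral}, $\beta(z_s,yx)-\beta(z_sy,x)=[z_s,y,x]$. So Lemma \ref{wiener} gives $\beta(z_s,yx)\sim\beta(z_sy,x)$.
\item If $E(y_0)=0$, then Proposition \ref{support} and Corollary \ref{mixing} give $\beta(x,y_0c_s)\sim0$.
\end{enumerate}
In both rules $x$ may be any contraction depending continuously on $s$. Using them alternately, with $y_0=(y-h)^*$ and then $y_0=(y-h)h^*$, we obtain
\begin{equation*}
\beta(z_s,c_s)\sim\beta(z_sy,y^*c_s)\sim\beta(z_sy,h^*c_s)\sim\beta(z_s,yh^*c_s)\sim\beta(z_s,hh^*c_s).
\end{equation*}
In other words,
\begin{equation*}
\epsilon(\eta):=\sup_{\norm z,\norm c\leq1}\Av\bigl|\beta(zU_s,U_s^*fc)\bigr|\longrightarrow0.
\end{equation*}

Now fix contractions $z,c$ and a Borel function $g$ bounded by $1$, and put $x=g(Q)fc$. The form $S$ satisfies \eqref{Scentral} for $u^l$, and $u$ commutes with $U_s$. So for every $l$,
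\begin{align*}
T(zU_s,U_s^*x)&=T(zu^l,u^{-l}x)+[zu^l,U_s,U_s^*u^{-l}x]\\
&\quad+\beta(zu^lU_s,U_s^*u^{-l}x)-\beta(zU_s,U_s^*x).
\end{align*}
Apply $J_\eta$ to both sides. The first term on the right does not depend on $s$. The second is bounded, and by Lemma \ref{compact} it tends to zero for each $s$ as $l\to\infty$. Each of the last two contributes at most $2\epsilon(\eta)$, because $f$ commutes with $u$ and $g(Q)$. Hence
\begin{equation*}
\bigl|J_\eta T\bigl(zU_s,U_s^*g(Q)fc\bigr)\bigr|\leq4\epsilon(\eta).
\end{equation*}
By Proposition \ref{jump}, $fc\in\Ort$ for every $c\in M$. Taking $c=b_1^*$ gives $fE(b_1^*b_1)=0$, so $b_1f=0$. By Corollary \ref{gram}, $f=0$.
\end{proof}

\begin{proof}[Proof of Corollary C]
We first check that $W^*(Q)$ is $\Gamma$-stable. Suppose that the free Fisher information is finite, with conjugate variables $\xi_j$. Then the $X_j$ have no atoms, and $\xi_jX_j-X_j\xi_j$ is a conjugate for $\delta_j$, as one sees by expanding $\tau(\xi_jX_jx)-\tau(\xi_jxX_j)$. So Theorem B applies if $P$ involves at least two variables. If $P\in\C[X_j]$, we may take $Q=X_j$, and Theorem A applies with $B$ generated by the remaining variables.

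Suppose instead that the $X_j$ are free and without atoms. Then every $\delta_j$ has conjugate $0$, and Theorem B applies unless $P\in\C[X_j]$. In that case $W^*(Q)=W^*(X_j)$ is a diffuse amenable free factor of $M$, and is $\Gamma$-stable by Houdayer's theorem \cite{houdayer}.

Now let $N$ be an amenable W$^*$-subalgebra containing $P$. By Proposition \ref{full}, $W^*(P)\subset N\cap W^*(Q)$ is diffuse. Thus $N$ is diffuse, and it is hyperfinite by \cite{connes}, so $N'\cap M^\omega$ is diffuse. Therefore $N\subset W^*(Q)$. Applying this to $N=W^*(P,y)$, where $y$ is self-adjoint and commutes with $P$, shows that $\{P\}'\cap M=W^*(Q)$.

Finally, the standard generators of $\Gamma_q(\R^n)$ have finite free Fisher information for all $-1<q<1$, by the theorem of Miyagawa and Speicher \cite{ms}.
\end{proof}

\end{document}
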